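\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}\newcommand{\LL}{\mathbb L}
\newcommand{\g}{\mathfrak g}\newcommand{\gh}{\widehat{\mathfrak g}}
\newcommand{\Y}{\mathcal Y}\newcommand{\M}{\mathcal M}
\newcommand{\wt}{\widetilde}
\newcommand{\Res}{\operatorname{Res}}\newcommand{\tr}{\operatorname{tr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\title[Langlands duality for simple representations]{Langlands duality for
arbitrary simple representations of quantum affine algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the existence of the Langlands dual representations conjectured by
Frenkel and Hernandez for simple finite-dimensional modules over quantum
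affine algebras. The result holds in all non-simply laced types, both for
ordinary characters and for interpolating $(q,t)$-characters, which we
construct with non-negative coefficients. The conjectured uniqueness of the
dual is false. We also prove their positivity conjecture in type $B$, and a
$q$-character variant of it in all types. The proofs use wall-crossing for
moduli of quiver representations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\g$ be a non-simply laced simple Lie algebra, $\gh$ its untwisted affine
algebra, and ${}^L\gh$ the twisted affine algebra with the transposed Cartan
matrix. The deformed $\mathcal W$-algebras of \cite{FR1} indicate that the
finite-dimensional representations of $U_q(\gh)$ and $U_t({}^L\gh)$ are
related. In finite type such a relation is known \cite{L,FH0,M}. In affine
type, Frenkel and Hernandez \cite{FH} made three conjectures. They involve a
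map $\Pi$ on characters and a ring $\Y'_q$, both recalled below. Let $V$ be a
simple $U_q(\gh)$-module.
\begin{itemize}
\item[(I)] If the highest monomial of $V$ lies in $\Y_q'$, an interpolating
$(q,t)$-character joins $V$ to a $U_t({}^L\gh)$-module. For prime $V$ this
module is unique up to a spectral shift \cite[Conjecture 3.10]{FH}.
\item[(II)] $\Pi(\chi(V))$ dominates the character of a simple
$U_t({}^L\gh)$-module with the expected highest weight
\cite[Conjecture 2.2]{FH}.
\item[(III)] $\Pi(\chi(V))$ is the character of a $U_t({}^L\gh)$-module
\cite[Conjecture 2.4]{FH}.
\end{itemize}
The main theorem of \cite{FH} gives dual modules for Kirillov--Reshetikhin
modules and their irreducible tensor products. Guo, Li and Wang \cite{GLW}
proved (II) and (III) for snake modules of type $B$.

In this paper we prove (II) and the existence statement of (I) for all $\g$
and all $V$. We disprove the uniqueness statement of (I). We prove (III) for
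all modules of type $B$, and a variant of (III) for $q$-characters in all
types. We do not prove (III) itself in types $C$, $F$ and $G$.

The main idea is the following. Let $r$ be the lacing number. We reduce the
spectral parameters in the quiver of Hernandez--Leclerc \cite{HL} modulo $2r$.
For one stability condition, the framed moduli spaces of this quiver compute
the $q$-character of $V$ at $q=e^{\pi i/r}$. For another, their cohomology
carries an action of the simply laced Yangian whose characters fold to those
of $U_t({}^L\gh)$. The monomials in $\Y'_q$ are unaffected by the walls between
the two. The other monomials are handled by a trace formula.

We use several earlier ideas. Specialized $q$-characters and their link with
the Frobenius map appear in \cite{FM}. Our Hecke operators follow
\cite{Na,V}, with the shuffle formulas of \cite{KS}; Yangian actions for other
stability conditions are considered in \cite{GMT}. Proposition \ref{simple} is
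a cohomological version of Negu\c{t}'s descriptions of simple modules
\cite{N1,N2} and of the covering theorem of \cite{NW}. Section \ref{theta}
adapts the theta functions and positivity arguments of \cite{GHKK,B,DM}. The
principal results quoted without proof are those of \cite{GTL,MR,NW}.

Sections \ref{usual} and \ref{qchar} contain the statements, for ordinary
characters and for $q$-characters respectively. Section \ref{quivers} treats
general framed quivers. The results on $q$-characters are proved in Section
\ref{cyclic}, and those on ordinary characters in Section \ref{general}.

\section{Duality for the ordinary characters}\label{usual}

Let $(C_{ii'})_{i,i'\in I}$ be the Cartan matrix of $\g$, with symmetrizers
$r_i\in\{1,r\}$, and put $b_{ii'}=r_iC_{ii'}$. Let $P$ be the weight lattice
and $P'=\bigoplus_i\Z(r/r_i)\omega_i$. The map $\Pi$ identifies $P'$ with the
weight lattice of ${}^L\g$ by $(r/r_i)\omega_i\mapsto\check\omega_i$. Applied to
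a character, it discards the weights outside $P'$. We write $\chi$ and
$\chi^L$ for ordinary characters, and $\succeq$ for coefficientwise
inequality. The parameters $q,t\in\C^\times$ are multiplicatively independent.
Modules over quantum affine algebras are finite-dimensional and of type 1.

\begin{thm}\label{A}
Let $V$ be a simple $U_q(\gh)$-module of highest weight $\lambda\in P'$. There
is a simple $U_t({}^L\gh)$-module $V^L$ of highest weight $\Pi(\lambda)$ with
$\Pi(\chi(V))\succeq\chi^L(V^L)$.
\end{thm}

\begin{thm}\label{Btype}
If $\g$ has type $B_n$, then $\Pi(\chi(V))$ is the character of a
$U_t({}^L\gh)$-module for every $U_q(\gh)$-module $V$.
\end{thm}

Theorem \ref{A} makes no assumption on the Drinfeld polynomials beyond their
degrees, so it is not a consequence of (I).

\section{Duality for the $q$-characters}\label{qchar}

\subsection{Reminder on $q$-characters}

We write $Y_{i,a}$ and $A_{i,a}$ ($a\in\Z$) for the monomials $Y_{i,q^a}$ and
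$A_{i,q^a}$ of \cite{FR2}. Thus $\Y_q=\Z[Y_{i,a}^{\pm1}]$ and
$$A_{i,a}=Y_{i,a-r_i}Y_{i,a+r_i}\prod_{i'\ne i}\
\prod_{s=0}^{-C_{i'i}-1}Y^{-1}_{i',\,a+C_{i'i}+1+2s}.$$
Put $\epsilon=e^{\pi i/r}$ and $K=I\times\Z/2r$. A bar denotes the
specialization $q=\epsilon$, that is, reduction of $a$ modulo $2r$. Let $M$ be
a dominant monomial and $v\in\N^K$. We denote by $\mu_M(v)$ the total
multiplicity in $\chi_q(L(M))$ of the monomials $M\prod A_{i,a}^{-1}$ with
$v_k$ factors in each class $k\in K$.

A \emph{cycle} is a subset $j=\{i\}\times(c+2r_i\Z)$ of $K$. It has $r/r_i$
elements. Let $J$ be the set of cycles, and embed $\Z^J$ in $\Z^K$ by the
indicator functions $1_j$. Put $W_j=\prod_{(i,c)\in j}\bar Y_{i,c+r_i}$. Then
\begin{equation}\label{graph}
\prod_{k\in j}\bar A_k=W_j^2\prod_{j'\sim j}W_{j'}^{-1}
\end{equation}
for a graph structure on $J$. For $\g=B_n,C_n,F_4,G_2$ this graph consists of
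two copies of $A_{2n-1},D_{n+1},E_6,D_4$ respectively. Let $\mathfrak a$ be
the semisimple Lie algebra with Dynkin diagram $J$.

Laurent monomials in the $W_j$ are called \emph{periodic}. The ring $\Y'_q$ of
\cite{FH} is spanned by the Laurent monomials in the products
$\prod_{s=0}^{r/r_i-1}Y_{i,a+2s}$. These are exactly the monomials $m$ with
$\bar m$ periodic. Let $\widehat\Pi:\Y_q\to\Y'_q$ discard all other monomials.

The variables of the target $\Y^L_t$ of the twisted $t$-character $\chi^L_t$
\cite{H} can be indexed as $Z_{j,b}$ with $(j,b)\in J\times\Z$. Here $Z_{j,b}$
is $W_j$ with spectral parameters multiplied by $t^b$, so it becomes $W_j$ at
$t=1$. The root monomials are
$B_{j,b}=Z_{j,b-1}Z_{j,b+1}\prod_{j'\sim j}Z_{j',b}^{-1}$; see
\cite[Lemmas 3.8 and 5.2]{FH}. We use two known results.
\begin{itemize}
\item[(F1)] For a semisimple Lie algebra, identify $Y_{i,a}$ with the
eigenvalue $(u-a+r_i)/(u-a-r_i)$ of the $i$th Cartan current of its Yangian.
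Then the simple modules over the Yangian and over the quantum affine algebra
with a given dominant highest monomial have the same $q$-character \cite{GTL}.
\item[(F2)] For each component of $J$, the substitution
$Y_{j,b}\mapsto Z_{j,b}$ sends $t$-characters of simple modules over the
corresponding simply laced quantum affine algebra to twisted $t$-characters of
simple $U_t({}^L\gh)$-modules \cite[Theorem 1.4]{NW}.
\end{itemize}
An element of $\N[W_j^{\pm1}]$ is \emph{admissible} if it is the character of a
$U_t(\widehat{\mathfrak a})$-module with spectral parameters in $t^\Z$, the
$W_j$ standing for the fundamental weights. Admissible characters are closed
under sums and products. By (F2), each has the form $\chi_t^L(V^L)|_{t=1}$ for
an actual module $V^L$. Taking weights and applying $\Pi$ then gives
$\chi^L(V^L)$.

\subsection{Positive interpolating $(q,t)$-characters}

We recall the definitions of \cite[Sections 3 and 5]{FH}. Take variables
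$\wt Y_{i,z}$ with $z\in q^\Z t^\Z$. Let $\mathcal G$ be the group generated by
the products $\prod_{s=0}^{r/r_i-1}\wt Y_{i,zq^{2s}}$. Consider the ring
generated by $\mathcal G$, a variable $\alpha$ (called $\beta$ in \cite{FH}
when $r=3$), and the $\alpha\wt Y_{i,z}^{\pm1}$. It has specializations $\Pi_q$
to $\Y_q$, given by $t=\alpha=1$, and $\Pi_t$ to $\Y^L_t$, given by
$q=\epsilon$ and $\alpha=0$. Its quotient by $\ker\Pi_q\cap\ker\Pi_t$ is
$\wt\Y_{q,t}$. The monomial $\wt A_{i,z}$ is the usual root monomial with its
two positive factors replaced by $\wt Y_{i,z(q^{r_i}t)^{\pm1}}$.

A module $V^L$ is \emph{Langlands dual} to $V$ if there are a dominant monomial
$\wt M\notin\alpha\wt\Y_{q,t}$ and an element of
$\mathfrak K\cap\wt M\,\Z[\wt A_{i,z}^{-1},\alpha]$ which specializes to
$\chi_q(V)$ and $\chi_t^L(V^L)$. Such an element is an \emph{interpolating
$(q,t)$-character}. Here $\mathfrak K$ is the intersection of certain subrings
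$\mathfrak K_{i,q,t}$. These contain $\alpha$, and they map onto subrings whose
intersections are $\operatorname{Im}\chi_q$ and $\operatorname{Im}\chi_t^L$
\cite[Lemmas 3.9 and 5.3]{FH}. Since $\alpha$ maps to $(1,0)$,
\begin{equation}\label{CRT}
(\Pi_q,\Pi_t):\mathfrak K\xrightarrow{\ \sim\ }
\operatorname{Im}\chi_q\times\operatorname{Im}\chi^L_t .
\end{equation}

If the coefficient $1-\alpha$ is allowed, \eqref{CRT} makes the existence of an
interpolation a formal matter, and no inequality of characters follows. We
therefore ask for more. An interpolating $(q,t)$-character is \emph{positive}
if it is a sum of monomials $\wt M\prod\wt A^{-1}_{i,z}$ lying in $\mathcal G$
and of terms $\alpha\wt M\prod\wt A^{-1}_{i,z}$. In that case
$\Pi(\chi(V))\succeq\chi^L(V^L)$.

\subsection{Main theorems}

\begin{thm}\label{main}
For every dominant monomial $M\in\Y'_q$, the module $L(M)$ has a simple
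Langlands dual, with a positive interpolating $(q,t)$-character.
\end{thm}

The highest monomial of this dual is given by \eqref{N}. The next theorem is
the analogue of (III) with $\widehat\Pi$ in place of $\Pi$.

\begin{thm}\label{branch}
For every $U_q(\gh)$-module $V$ with $\chi_q(V)\in\Y_q$ there is a
$U_t({}^L\gh)$-module $V^\natural$ such that
$\widehat\Pi(\chi_q(V))|_{q=\epsilon}=\chi^L_t(V^\natural)|_{t=1}$.
\end{thm}

We will deduce Theorem \ref{main} from the following criterion.

\begin{lem}\label{crit}
Let $M\in\Y'_q$ and $N\in\Y_t^L$ be dominant, with $\bar M=N|_{t=1}$. Suppose
that for each $n\in\N^J$, the monomials $N\prod B_{j,b}^{-1}$ with $n_j$ factors
of each index $j$ have total multiplicity at most $\mu_M(n)$ in
$\chi^L_t(L(N))$. Then a positive interpolating $(q,t)$-character joins $L(M)$
to $L(N)$.
\end{lem}

\begin{proof}
A \emph{packet} is a lift of a cycle $j$ to $I\times\Z$. The products
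$\prod\wt Y_{i,q^{c+r_i}t^b}$ and $\prod\wt A_{i,q^ct^b}$ over a packet lie in
$\mathcal G$, and $\Pi_t$ sends them to $Z_{j,b}$ and $B_{j,b}$. This is
immediate for consecutive lifts. It follows for all lifts, because
$\wt Y_{i,zq^{2r}}/\wt Y_{i,z}$ lies in $\mathcal G$ and has image $1$.

Group the factors of $M$ into packets matched with the factors of $N$. This
gives a dominant $\wt M\in\mathcal G$ with specializations $M$ and $N$. By
hypothesis, the monomials of $\chi^L_t(L(N))$, counted with multiplicity,
inject into those of $\chi_q(L(M))$ so that $n$ is preserved. For each matched
pair, grouping the factors $A_{i,a}^{-1}$ into packets gives a common lift
$\wt M\prod\wt A^{-1}_{i,z}\in\mathcal G$. Lift each remaining monomial of
$\chi_q(L(M))$ to a term $\alpha\wt M\prod\wt A^{-1}_{i,z}$. The sum has the
required specializations, so it lies in $\mathfrak K$ by \eqref{CRT}.
\end{proof}

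\subsection{Example: the dual is not unique}

Take $\g=B_2$ with $r_1=2$. We have
$$\chi_q(L(Y_{1,0}))=Y_{1,0}\bigl(1+A_{1,2}^{-1}(1+A_{2,4}^{-1}
(1+A_{2,2}^{-1}(1+A_{1,4}^{-1})))\bigr).$$
The modules $L(Y_{1,0})$ and $L(Y_{1,6})$ are dual to each other, and the only
dominant monomials of their tensor product are $M=Y_{1,0}Y_{1,6}$ and $1$. So
$L(M)$ has dimension $24$ and is prime. Put $x=\bar A_{1,2}^{-1}$,
$x'=\bar A_{1,0}^{-1}$ and $s=\bar A_{2,0}^{-1}\bar A_{2,2}^{-1}$. The
generating function of the $\mu_M(n)$, $n\in\N^J$, is
$$(1+x+xs+xsx')(1+x'+x's+x'sx).$$
Indeed, removing the trivial module subtracts $xsx'$, and the product of the
two monomials of weight zero adds it back. This is the normalized character of
the $\mathfrak{sl}_4$-module $\C^4\otimes(\C^4)^*$. There are simple
$U_t(\widehat{\mathfrak{sl}}_4)$-modules of highest weight $\omega_1+\omega_3$
and of dimensions $15$ and $16$. By (F2) and Lemma \ref{crit}, both fold to
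simple Langlands duals of $L(M)$, with positive interpolations. Thus the
uniqueness statement in (I) is false.

\section{Framed quivers}\label{quivers}

\subsection{Interior cohomology}

In this section $K$ is any finite set. Consider a finite quiver on
$K\sqcup\{\infty\}$ without loops at $\infty$, whose arrows $\gamma$ have
weights $w_\gamma\in\Z$. A representation is \emph{framed} if it has dimension
$1$ at $\infty$, and \emph{unframed} if it has dimension $0$ there. Let
$\theta\in\mathbb R^K$, viewed as a linear form on dimension vectors. A framed
representation is \emph{$\theta$-stable} if $\theta$ is negative on its nonzero
unframed subrepresentations and positive on its nonzero unframed quotients.
Only finitely many dimension vectors matter at a time, and the words
``generic'' and ``small'' refer to these.

For generic $\theta$ and $v\in\N^K$, the moduli space $\M^\theta(v)$ of stable
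framed representations is smooth, and projective over the affine variety of
semisimple representations \cite{K}. Rescaling all arrows contracts the latter
to a point, whose fibre is the nilpotent locus. The cohomology of
$\M^\theta(v)$ is even and is generated by the Chern classes of the
tautological bundles \cite{FrR}. The same then holds equivariantly for the
torus $T=\C^\times$ which acts on the arrows with weights $w_\gamma$.

For a $T$-variety $X$, let $H(X)$ be $H_T^*(X,\C)$ with the equivariant
parameter set to $1$. Let $H_!(X)\subset H(X)$ be the image of the compactly
supported cohomology. By the localization theorem,
\begin{equation}\label{loc}
H(X)=H^*(X^T),\qquad H_!(X)=\operatorname{Im}\bigl(H^*_c(X^T)\to H^*(X^T)\bigr).
\end{equation}
We define $H_!$ in the same way with coefficients in an equivariant complex.
Its dimension does not increase on restriction to a $T$-stable open subset $U$,
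since $H_c(U)\to H(U)$ factors through $H_c(X)\to H(X)$. Put
$\iota^\theta(v)=\dim H_!(\M^\theta(v))$.

\begin{lem}\label{nocrit}
Let $\Omega$ be a linear combination of traces of closed paths of weight zero.
If $\Omega$ has no critical point on $X=\M^\theta(v)$, then $\iota^\theta(v)=0$.
\end{lem}

\begin{proof}
Since $\Omega$ is $T$-invariant, its restriction to $X^T$ has no critical point
either. By \eqref{loc}, $\iota^\theta(v)$ is the rank of the intersection form
on $H_*(X^T)$. This homology is carried by the nilpotent locus, which is compact
and on which $\Omega=0$. The gradient flow of $\operatorname{Re}\Omega$ moves
that locus off itself, so the form vanishes.
\end{proof}

\subsection{Wall-crossing}

Let $(\,,)$ be the Euler form $\dim\operatorname{Hom}-\dim\operatorname{Ext}^1$.
Let $\hat v$ be $v$ extended by $1$ at $\infty$, and put
$\langle v,d\rangle=(d,\hat v)-(\hat v,d)$ for unframed $d$.

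Let $\delta\in\N^K$ be primitive, let $\theta$ be generic in $\delta^\perp$, and
let $\theta_\pm$ be close to $\theta$ with $\pm\theta_\pm(\delta)>0$. For
$d\in\N_{>0}\delta$, let $IC_d$ be the intersection complex of the moduli space
of $\theta$-semistable unframed representations of dimension $d$. We normalize
it to be the constant sheaf on the stable locus, and set $IC_d=0$ if that locus
is empty. Put $b_d=\dim H_!(IC_d)$. Let $E_d(x)=1+x$ if $(d,d)$ is odd, and
$E_d(x)=(1-x)^{-1}$ otherwise.

\begin{prop}\label{wall}
For every $v$,
$$\sum_{l\in\Z}\iota^{\theta_-}(v+l\delta)x^l=
\sum_{l\in\Z}\iota^{\theta_+}(v+l\delta)x^l\cdot
\prod_{k\ge1}E_{k\delta}(x^k)^{b_{k\delta}\langle v,k\delta\rangle}.$$
In particular, if $\langle v,\cdot\rangle=0$, then $\iota^\theta(v)$ is the same
for all generic $\theta$.
\end{prop}

\begin{proof}
We work with classes of mixed Hodge modules on the varieties of semisimple
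representations, multiplied by push-forward along the finite map $\oplus$. Let
$\LL$ be the class of the affine line, and let $\LL^{1/2}$ be a line element.
Put $c=(\delta,\delta)$. Let $\mathfrak M_d$ be the stack of $\theta$-semistable
unframed representations. The theorem of Meinhardt and Reineke
\cite[Theorem 1.1]{MR} applies because the Euler form is symmetric on
$\Z\delta$. It gives
\begin{align*}
A(x)&:=\sum_{k\ge0}(-\LL^{1/2})^{k^2c}[\mathfrak M_{k\delta}]x^k\\
&=\operatorname{Sym}\Bigl(\sum_{k\ge1}
\frac{(-\LL^{1/2})^{k^2c}[IC_{k\delta}]}{\LL-1}x^k\Bigr).
\end{align*}
The cohomology of $IC_{k\delta}$ is pure, by the contracting action. Its class
is a rational function of $\LL$ by this formula. Hence it is even.

A $\theta$-semistable framed representation has a unique maximal unframed
quotient with $\theta=0$, and the kernel is $\theta_-$-stable. It also has a
unique maximal unframed subrepresentation with $\theta=0$, and the quotient is
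$\theta_+$-stable. Conversely, all such extensions are semistable. Put
$\mathsf M_\pm=\sum_l(-\LL^{1/2})^{l^2c}[\M^{\theta_\pm}(v+l\delta)]x^l$.
Comparing the two stratifications gives
$\mathsf M_-\,A(\LL^{-(\delta,\hat v)}x)=\mathsf M_+\,A(\LL^{-(\hat v,\delta)}x)$.
Therefore
$$\mathsf M_-=\mathsf M_+\operatorname{Sym}\Bigl(\sum_{k\ge1}
\frac{\LL^{\langle v,k\delta\rangle}-1}{\LL-1}
(-\LL^{1/2})^{k^2c}[IC_{k\delta}]x^k\Bigr).$$
No denominators remain, so we may forget the Hodge structures and set
$\LL^{1/2}=1$. By the decomposition theorem, all terms come from direct sums of
shifted $T$-equivariant simple perverse sheaves. On such complexes the
$\Z/2$-graded functor $H_!$ is additive, and it commutes with products and
symmetric powers by the K\"unneth formula. Take its superdimension and replace
$x$ by $(-1)^cx$.
\end{proof}

\subsection{Hecke operators}\label{hecke}

Suppose that $K$ is partitioned into oriented cycles $j\in J$ of total weights
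$w_j\ne0$; a loop counts as a cycle. Suppose also that no other arrow joins two
vertices of the same cycle. For a real function $h$ on the arrows of the
cycles, define
\begin{equation}\label{thetah}
\theta_h(d)=\sum_\gamma h(\gamma)\,(d_{s(\gamma)}-d_{t(\gamma)}),
\end{equation}
where $s$ and $t$ denote source and target. Adding a constant to $h$ on a cycle
does not change $\theta_h$.

Assume that $h$ has a unique minimum on each cycle, and call that arrow
\emph{marked}. Put $\theta(h)=\theta_h-\eta$, where $\eta$ is a small generic
vector with positive entries. A framed representation is $\theta(h)$-stable if
and only if $\theta_h\le0$ on its unframed subrepresentations and $\theta_h>0$
on its nonzero unframed quotients.

Removing the marked arrow turns $j$ into a path. Let $S_j$ be the
representation of dimension $1_j$ in which the marked arrow is $0$ and the
other arrows of $j$ are $1$. Then $\theta_h(S_j)=0$. Moreover, $\theta_h$ is
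positive on proper initial segments of the path, and hence negative on proper
nonzero subrepresentations of $S_j$.

For collections $x,x'$ of variables attached to the vertices, put
$$\zeta(x,x')=\frac{\prod_\gamma\prod_{\xi\in x_{s(\gamma)},\,
\xi'\in x'_{t(\gamma)}}(\xi'-\xi+w_\gamma)}
{\prod_{k\in K}\prod_{\xi\in x_k,\,\xi'\in x'_k}(\xi'-\xi)}.$$
From now on $x$ denotes the Chern roots of the tautological bundles, with the
root $0$ at $\infty$. Let $S_j(z)$ have one variable at each vertex of $j$. The
first is $z$, and the others are determined by the vanishing of
$\xi'-\xi+w_\gamma$ along unmarked arrows. Define
$$\Psi_j(u)=\frac{\zeta(S_j(u),x)}{\zeta(x,S_j(u))},\qquad
g_{jj'}(u-z)=\frac{\zeta(S_j(u),S_{j'}(z))}{\zeta(S_{j'}(z),S_j(u))}.$$
Rational functions are expanded at infinity, and $\Res_u$ denotes the
coefficient of $u^{-1}$.

\begin{prop}\label{ops}
On $\bigoplus_vH(\M^{\theta(h)}(v))$ there are operators $e_j[\phi]$ and
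$f_j[\phi]$, of degrees $-1_j$ and $1_j$ and linear in $\phi\in\C[z]$, such that
\begin{gather*}
\Psi_j(u)f_{j'}[\phi]=f_{j'}[g_{jj'}(u-z)\phi]\Psi_j(u),\\
e_{j'}[\phi]\Psi_j(u)=\Psi_j(u)e_{j'}[g_{jj'}(u-z)\phi],\\
\bigl[e_j[\phi],f_{j'}[\phi']\bigr]=
\delta_{jj'}\,w_j\Res_u\phi(u)\phi'(u)\Psi_j(u).
\end{gather*}
They preserve $\bigoplus_vH_!(\M^{\theta(h)}(v))$ and are adjoint for its
nondegenerate intersection form.
\end{prop}

\begin{proof}
Let $E$ be stable and $S=S_j$. The description of stability gives the following
facts. We have $\operatorname{Hom}(E,S)=0$. An extension $0\to S\to E'\to E\to0$
is stable if and only if it is not split. A nonzero map from $S$ to a stable
$E'$ is injective and has stable cokernel. An unframed subrepresentation of $E'$
of dimension $1_j$ whose marked arrow is zero is isomorphic to $S$, since
otherwise an initial segment destabilizes $E'$.

Let $\mathcal P_j$ be the variety of these non-split extensions, with its maps
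$p$ to $\M^{\theta(h)}(v)$ and $p'$ to $\M^{\theta(h)}(v+1_j)$. The map $p$ is the
projective bundle with fibre $\mathbb P\operatorname{Ext}^1(E,S)$. The universal
subrepresentation has Chern roots $S_j(z)$, where $z=c_1(\mathcal O(1))$.

On the other hand, $\mathcal P_j$ lies in the product, over
$\M^{\theta(h)}(v+1_j)$, of the projectivized tautological bundles at the
vertices of $j$. It is cut out by the conditions that the chosen lines form a
subrepresentation with zero marked arrow. For fixed lines these are independent
linear conditions on the arrows, so the zero locus is transverse. In particular
$p$ and $p'$ are proper.

Put $e_j[\phi]=p_*\phi(z)p'^*$ and $f_j[\phi]=p'_*\phi(z)p^*$. All assertions
except the commutator now follow from the projection formula. The two
descriptions of $\mathcal P_j$ give, for a symmetric polynomial $F$,
\begin{align}
e_j[\phi]F&=\Res_z\frac{\phi(z)F(x\sqcup S_j(z))}{\zeta(x,S_j(z))},\notag\\
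f_j[\phi]F&=\sum_{x'\subset x}\phi(x'_0)\,\nu(x')\,F(x\setminus x')\,
\zeta(x',x\setminus x').\label{shuffle}
\end{align}
Here $x'$ consists of one root at each vertex of $j$, $x'_0$ is its root at the
first vertex, and $\nu(x')$ is the factor $\xi'-\xi+w_\gamma$ of the marked
arrow.

In $e_j[\phi]f_{j'}[\phi']F$ we sum over $x'\subset x\sqcup S_j(z)$. The terms
with $x'\subset x$ give $f_{j'}[\phi']e_j[\phi]F$. There are no other terms
unless $j=j'$. The term $x'=S_j(z)$ gives the stated right side, because
$\nu(S_j(z))=w_j$.

It remains to consider the terms where $x'$ meets $S_j(z)$ in a fixed proper
nonempty subset. They vanish if an unmarked arrow leaves this subset. Otherwise
$x''=x'\cap x$ is supported on a proper initial segment. After taking the
residue, these terms have the form
$\sum_{x''}R(x'',x\setminus x'')\,\zeta(x'',x\setminus x'')$ with $R$ a
polynomial. As in \eqref{shuffle}, this is a push-forward from the variety of
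subrepresentations of dimension one along that segment. Such subrepresentations
have $\theta_h>0$, so this variety is empty.
\end{proof}

\begin{lem}\label{yang}
Suppose that $\Psi_j(u)=\pm1+O(u^{-1})$ and
$g_{jj'}(u)=\pm(u-\beta_{jj'})/(u+\beta_{jj'})$, where $\beta$ is a positive
multiple of a symmetrized Cartan matrix of finite type. Then the joint spectrum
of the $\Psi_j(u)/\Psi_j(\infty)$ on
$\bigoplus_{v\in v_0+\Z^J}H_!(\M^{\theta(h)}(v))$ is a sum of $q$-characters of
simple highest weight modules over the corresponding Yangian, one for each
composition factor.
\end{lem}

\begin{proof}
The signs $\varsigma_{jj'}=g_{jj'}(\infty)$ are symmetric, because
$g_{jj'}(u)g_{j'j}(-u)=1$. Also $\varsigma_{jj}=1$, because
$g_{jj}(u)=(u-w_j)/(u+w_j)$. Order $J$. In degree $v_0+n$, multiply $e_j$ by
$\prod_{j'<j}\varsigma_{jj'}^{n_{j'}}$ and $f_j$ by
$\prod_{j'>j}\varsigma_{jj'}^{n_{j'}}$. After rescaling each $e_j$ by a
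constant, Proposition \ref{ops} becomes the list of Drinfeld's relations, except
for those involving only the $e_j$ or only the $f_j$.

The algebra defined by this shorter list is spanned by ordered products of
$f$'s, Cartan generators and $e$'s. So it has a unique simple module of each
highest weight. That module is the simple Yangian module, since the Yangian is a
quotient. Finally, our module has finite-dimensional weight spaces with weights
bounded above, so its composition factors are of this kind.
\end{proof}

\section{The cyclic quiver}\label{cyclic}

\subsection{Simple modules}

Let $M\in\Y_q$ be dominant and $\ell\in\{1,2r\}$. The quiver $\Gamma_\ell$ has
vertex set $(I\times\Z/\ell)\sqcup\{\infty\}$ and the following arrows:
\begin{itemize}
\item $(i,c)\to(i',c-b_{ii'})$ of weight $b_{ii'}$, whenever $b_{ii'}\neq0$;
\item for each factor $Y_{i,a}$ of $M$, an arrow $\infty\to(i,a+r_i)$ of weight
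$-a-r_i$ and an arrow $(i,a-r_i)\to\infty$ of weight $a-r_i$.
\end{itemize}
We impose no relations. The arrows with $i=i'$ form cycles as in Section
\ref{hecke}. Let $\theta^\circ$ have negative entries. Then
$\theta^\circ$-stability means generation by the line at $\infty$.

If $\xi$ is a Chern root at $(i,c)$ and $a\in\Z$, give $\xi+a$ the class $c+a$
modulo $\ell$. Expand $M\prod_\xi A_{i,\xi}^{-1}$ formally in symbols $Y_{i,a}$.
For one variable $u$ at $(i,c)$, the ratio $\zeta(u,x)/\zeta(x,u)$ is obtained,
up to sign, by the substitution
\begin{equation}\label{rule}
Y_{i,a}\longmapsto
\frac{(u-a+r_i)^{[a\equiv c+r_i]}}{(u-a-r_i)^{[a\equiv c-r_i]}},
\qquad Y_{i',a}\longmapsto1\quad(i'\ne i).
\end{equation}
A bracket is $1$ if the congruence holds and $0$ otherwise. Indeed, a factor of
$M$ gives the terms of its two framing arrows. The image of $A_{i',\xi}^{-1}$
telescopes to
$(u-\xi-b_{ii'})^{[\xi\equiv c-b_{ii'}]}/(u-\xi+b_{ii'})^{[\xi\equiv c+b_{ii'}]}$,
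which gives the terms of the remaining arrows.

\begin{prop}\label{simple}
For the quiver $\Gamma_{2r}$ we have $\iota^{\theta^\circ}(v)=\mu_M(v)$.
\end{prop}

\begin{proof}
First take $\ell=1$. The cycles are loops and $\theta(h)=\theta^\circ$. By
\eqref{rule}, Lemma \ref{yang} applies with $\beta=(b_{ii'})$. We claim that
$\bigoplus_vH_!$ is simple.

Let $v\neq0$ and $X=\M^{\theta^\circ}(v)$, and let $\omega\in H(X)$ be killed by
all $e_i[\phi]$. The projective bundle theorem gives $p'^*\omega=0$ on every
$\mathcal P_i$. Let $X_0\subset X^T$ be the nilpotent locus. Every point of $X_0$
has a homogeneous subrepresentation $S_i$, so the preimage of $X_0$ in
$\bigsqcup_i\mathcal P_i^T$ is projective and surjects onto $X_0$. The space
$H^*(X^T)=H^*(X_0)$ is pure, because $X^T$ is smooth and $X_0$ is projective. It
therefore injects into the cohomology of that preimage \cite[8.2.5]{D}. Hence
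$\omega=0$.

It follows that every nonzero submodule contains the line of degree $0$. The
orthogonal complement of the submodule generated by this line is then zero,
which proves the claim.

A point of $X^T$ is a $\Z$-graded representation generated by $\infty$, with
$\infty$ in degree $0$, in which each arrow $\gamma$ lowers the degree by
$w_\gamma$. The degrees are the eigenvalues of the Chern roots. By \eqref{loc}
and (F1), the multiplicity of $M\prod A_{i,a}^{-\tilde v_{i,a}}$ in
$\chi_q(L(M))$ is $\dim H_!$ of the fixed locus with graded dimension $\tilde v$.
The fixed loci for $\Gamma_{2r}$ are the same varieties, grouped by the
reduction of $\tilde v$ modulo $2r$. Apply \eqref{loc} again.
\end{proof}

\subsection{The dual Yangian}

From now on $\Gamma=\Gamma_{2r}$, whose cycles form the set $J$ of Section
\ref{qchar}. Label the arrow $(i,a+r_i)\to(i,a-r_i)$ by $\bar Y_{i,a}$. The
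exponents of a monomial $m$ in the $\bar Y_{i,a}^{\pm1}$ then define a function
$u(m)$ on the arrows of the cycles. Counting degrees in \eqref{rule} gives
\begin{equation}\label{pair}
\langle v,\cdot\rangle=\theta_{u(m)},\qquad m=\bar M\bar A^{-v}.
\end{equation}
This form vanishes exactly when $m$ is periodic.

Fix $h$ as in Section \ref{hecke}. Let $\kappa_h$ send the marked variable of
each cycle $j$ to $W_j$, and the unmarked variables to $1$. It fixes periodic
monomials.

\begin{prop}\label{dual}
Put $X_{v_0}=\sum_{v\in v_0+\Z^J}\iota^{\theta(h)}(v)\,
\kappa_h(\bar M\bar A^{-v})$. If this sum is finite, it is admissible. Moreover,
$X_0$ always dominates an admissible character of highest weight
$\kappa_h(\bar M)$.
\end{prop}

\begin{proof}
Let $(i,c_j)$ be the first vertex of $j$. The marked variable is
$\bar Y_{i,c_j+r_i}$, and $S_j(u)$ has the entry $u-2r_ik$ at $(i,c_j-2r_ik)$ for
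$0\le k<r/r_i$. The product of the substitutions \eqref{rule} over these entries
telescopes. Up to sign, $\Psi_j(u)$ is thus obtained by
\begin{equation}\label{tele}
Y_{i,a}\longmapsto\frac{u-b+r}{u-b-r},\quad b=a+r-r_i,\qquad
\text{if }a\equiv c_j+r_i\bmod 2r,
\end{equation}
all other symbols being sent to $1$.

Apply \eqref{tele} to the product of the $A^{-1}$ over $S_{j'}(z)$. By
\eqref{graph}, for $j\ne j'$ we get $g_{jj'}=\pm1$ unless $j\sim j'$. If
$j\sim j'$, then
$$g_{jj'}(u)=\pm\frac{u+s_{jj'}+r}{u+s_{jj'}-r}\quad\text{with}\quad
s_{jj'}\in\Z,\quad s_{jj'}\equiv c_{j'}-c_j\bmod r.$$
The identity $g_{jj'}(u)g_{j'j}(-u)=1$ gives $s_{j'j}=-s_{jj'}$. Since $J$ is a
forest, we can write $s_{jj'}=s_j-s_{j'}$ with $s_j\equiv-c_j\bmod r$. Use the
coordinate $u+s_j$ on the cycle $j$. As $w_j=2r$, Lemma \ref{yang} now applies,
with $\beta$ equal to $r$ times the Cartan matrix of $\mathfrak a$.

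By \eqref{tele}, the $\mathfrak a$-weight in degree $v$ is
$\kappa_h(\bar M\bar A^{-v})$. Stable representations are indecomposable, so at a
fixed point all degrees at the vertex $(i,c)$ are congruent to $c$ modulo $2r$.
Hence all spectral parameters $b+s_j$ lie in $r\Z$. Divide them by $r$ and use
(F1). This proves the first assertion.

The line in degree $v=0$ is a highest weight line. Its monomial is dominant, and
it folds to
\begin{equation}\label{N}
N=\prod Z_{j,\,(a+r-r_i+s_j)/r}.
\end{equation}
The product is over the factors $Y_{i,a}$ of $M$ such that $\bar Y_{i,a}$ is the
marked variable of a cycle $j$. The corresponding composition factor is
finite-dimensional, which proves the second assertion.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{branch}}

Suppose that $\bar M\bar A^{-v}$ is periodic. Then \eqref{pair} and Propositions
\ref{wall} and \ref{simple} give
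\begin{equation}\label{flop}
\mu_M(v)=\iota^{\theta(h)}(v).
\end{equation}
The set of such $v$ is a union of cosets of $\Z^J$. So
$\widehat\Pi(\chi_q(L(M)))|_{q=\epsilon}$ is the sum of the corresponding
$X_{v_0}$. These are finite, hence admissible. Theorem \ref{branch} follows by
additivity.

If $M\in\Y'_q$, then \eqref{flop} holds for all $v\in\N^J$, and
$N|_{t=1}=\kappa_h(\bar M)=\bar M$. By (F2), $L(N)$ is a subquotient of the
folding of the composition factor found above. Thus Lemma \ref{crit} applies,
and Theorem \ref{main} follows.\qed

\section{Arbitrary highest monomials}\label{general}

Fix a large integer $D$ and put $\mathcal R=\Z[\bar Y_k^{\pm1}][y]/(y^{D+1})$.
Write $\hat y^d=y^{|d|}\bar A^{-d}$, where $|d|=\sum_kd_k$, and
$$\mathcal Z^\theta(M)=\bar M\sum_v\iota^\theta(v)\,\hat y^v\in\mathcal R.$$
Let $Q_j\in1+y\mathcal R$ be the character of the $j$th fundamental
$U_t(\widehat{\mathfrak a})$-module divided by $W_j$, written as a polynomial in
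the $\hat y^{1_{j'}}$.

\subsection{Changing a marked arrow}

Let $h$ be generic among the functions which attain their minimum on a given
cycle $j$ at two arrows $\sigma,\sigma'$. Deleting all minimal arrows cuts $K$
into \emph{segments}: the cycles $j'\ne j$ and two pieces $\delta,\delta'$ of
$j$. Here $\sigma$ goes from $\delta$ to $\delta'$. By \eqref{thetah}, $\theta_h$
vanishes exactly on the lattice $\Lambda$ of vectors which are constant on
segments. For $d\in\Lambda$ put $k(d)=d_\delta-d_{\delta'}$.

Let $h_\pm$ be close to $h$, with $\pm(h_\pm(\sigma)-h_\pm(\sigma'))>0$, and take
$\eta$ much smaller still. The straight path from $\theta(h_+)$ to $\theta(h_-)$
crosses exactly the walls $d^\perp$ with $d\in\Lambda$ and $k(d)\neq0$. With the
numbers $b_d$ taken at these crossings, put
$$F=\prod_dE_d(\hat y^d)^{|k(d)|\,b_d}.$$

\begin{lem}\label{special}
We have $F\succeq Q_j$.
\end{lem}

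\begin{proof}
\emph{Step 1: contraction.} Contract each segment to a vertex. This gives a
weighted quiver $\Gamma^c$, whose representations are those of $\Gamma$ in which
the arrows inside the segments are invertible. A subrepresentation of such a
representation has $\theta_h\le0$ by \eqref{thetah}, with equality exactly when
it is again of this kind. So for $\theta$ near $\theta_h$, the two notions of
semistability and of stable factors agree. The unframed moduli spaces for
$\Gamma^c$ are therefore $T$-stable open subsets of those for $\Gamma$. The Euler
forms also agree. Hence $b_d\ge b^c_d$ and $F\succeq F^c$, where the superscript
refers to $\Gamma^c$.

Call a segment \emph{adjacent} to a different segment $j'\neq j$ if the marked
variable of $j'$ occurs in the product of the $\bar A_k$ over that segment. By
\eqref{tele}, the arrows between the two then form opposite pairs of total weight
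$0$, together with one opposite pair of total weight $-2r$. If they are not
adjacent, there are only pairs of weight $0$.

By \eqref{graph}, each neighbour of $j$ in $J$ is adjacent to exactly one of
$\delta,\delta'$. The component of $j$ is a Dynkin diagram of type $ADE$. So,
after exchanging $\sigma$ and $\sigma'$ if necessary, the branches attached to
$\delta$ consist of a single chain $\delta=0,1,\dots,n$, possibly with $n=0$.
The exchange does not alter $F$. Let $a_l:l-1\to l$ and $a_l^*:l\to l-1$ be the
pairs of weight $-2r$ along this chain, and put $a_{n+1}=0$. Let $p_l$ be the
loop at $l\ge1$, and $p_0=\sigma'\sigma$.

\emph{Step 2: a vanishing statement.} Frame $\Gamma^c$ by one variable $Y$
lifting the label of $\sigma$. This adds arrows $\mathsf i:\infty\to\delta$ and
$\mathsf o:\delta'\to\infty$. We claim that, for $\Gamma^c$,
\begin{equation}\label{triv}
\mathcal Z^{\theta(h_+)}(Y)=\bar Y.
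\end{equation}
Consider the function of weight zero
$$\Omega=\mathsf o\sigma\mathsf i+\sum_{l=1}^n
\tr a_l^*(p_la_l-a_lp_{l-1})+\sum\tr b^*b.$$
The last sum is over the pairs $(b,b^*)$ of weight $0$ from Step 1. At a critical
point these pairs vanish, and
$$\sigma\mathsf i=0,\qquad\sigma a_1^*a_1=0,\qquad p_la_l=a_lp_{l-1},\qquad
a_la_l^*=a_{l+1}^*a_{l+1}.$$
Put $U_0=\ker\sigma$ and $U_l=a_lU_{l-1}$. By induction $p_lU_l=0$ and
$a_l^*U_l\subset U_{l-1}$. So $U$ is an unframed subrepresentation which is zero
at $\delta'$. On $\Lambda$, the form $\theta_{h_+}$ is a positive multiple of
$k$. Stability therefore forces $U_0=0$. Thus $\mathsf i=0$ and $k(v)\le0$. The
whole unframed part is then a quotient with $\theta_{h_+}\le0$, so $v=0$. Lemma
\ref{nocrit} now gives \eqref{triv}.

\emph{Step 3: conclusion.} The antisymmetrized Euler form vanishes on $\Lambda$,
because $\Z^J$ lies in its kernel and has corank one in $\Lambda$. So
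$\langle v,d\rangle=k(d)$ for this framing. Proposition \ref{wall} and
\eqref{triv} give $\mathcal Z^{\theta(h_-)}(Y)=\bar YF^c$. Contraction changes
neither the $g_{jj'}$ nor the $\Psi_j$ in degree $0$. Hence the second assertion
of Proposition \ref{dual} holds for $\Gamma^c$, with the same proof. Since
$\kappa_{h_-}(\bar Y)=W_j$, it gives $F^c\succeq Q_j$.
\end{proof}

\subsection{Theta functions}\label{theta}

To a crossing from $\theta_+$ to $\theta_-$ as in Proposition \ref{wall}, attach
the $\Z[y]$-algebra automorphism of $\mathcal R$ given on monomials by
\begin{equation}\label{auto}
m\longmapsto m\prod_{d\in\N_{>0}\delta}E_d(\hat y^d)^{\,b_d\,\theta_{u(m)}(d)}.
\end{equation}
By \eqref{pair}, it sends $\mathcal Z^{\theta_+}(M)$ to
$\mathcal Z^{\theta_-}(M)$ for every $M$. The elements
$\mathcal Z^\theta(Y_{i,a})$ and their inverses generate $\mathcal R$ over
$\Z[y]$. So the composite automorphism along a path from $\theta^\circ$ to
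$\theta$ does not depend on the path. We denote it by $g\mapsto g^\theta$.

For a monomial $m$, let $c_m(g)\in\Z[y]/(y^{D+1})$ be the coefficient of $m$ in
$g^{\theta+s\theta_{u(m)}}$ for $s\gg0$. It does not depend on the generic
$\theta$. Indeed, two choices are separated only by walls with
$\theta_{u(m)}(\delta)=0$, and these do not affect the coefficient of $m$.

The operator $C(g)=\sum_mc_m(g)m$ is the identity modulo $y$, hence invertible.
It commutes with multiplication by periodic monomials. It also commutes with the
shift $\rho:\bar Y_{i,a}\mapsto\bar Y_{i,a+2}$, which is a symmetry of the
unframed weighted quiver. Put $\vartheta_m=C^{-1}(m)$. For $g\in\mathcal R$, let
$[g]_m$ be the part of $g$ supported on the periodic multiples of $m$.

\begin{lem}\label{pos}
\textup{(a)} We have $\vartheta_m^\theta\succeq0$ for all generic $\theta$.

\textup{(b)} For generic $h$ we have
$[\vartheta_m^{\theta(h)}]_m\succeq m\prod_jQ_j^{n_j}$. Here $n_j$ is the value
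of $u(m)$ at the marked arrow of $j$, minus the minimum of $u(m)$ on $j$.
\end{lem}

\begin{proof}
(a) We treat the coefficient of $m'y^l$ by induction on $l$. Follow
$\theta+s\theta_{u(m')}$ as $s$ decreases from $+\infty$ to $0$. At the start the
coefficient is $0$ or $1$. Each wall is crossed in the direction for which the
monomials $m'\bar A^{k\delta}$ are multiplied by
$\prod_d E_d(\hat y^d)^{b_d|\theta_{u(m')}(d)|}$. So the coefficient changes by a
non-negative combination of coefficients of lower degree in $y$.

(b) Follow $\theta(h+su(m))$ as $s$ decreases from $+\infty$ to $0$. At the start
$[\vartheta_m]_m=m$, and the marked arrows minimize $u(m)$. By the proof of (a),
$[\vartheta_m]_m$ never decreases. Since $h$ is generic, the marks change one at
a time, as in Lemma \ref{special}. Suppose that the mark of $j$ changes, and that
the value of $u(m)$ at the marked arrow increases by $n$. Then the part of
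$\vartheta_m$ supported on the periodic multiples of $m\bar A^{\Lambda}$ is
multiplied by $F^n$. By (a) and Lemma \ref{special}, the new value of
$[\vartheta_m]_m$ dominates $Q_j^n$ times the old one. For each $j$ these
integers $n$ add up to $n_j$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}

Every simple module is a tensor product of spectral shifts of simple modules
whose highest monomials lie in $\Y_q$ and involve only one fixed component of $J$
(see \cite[Section 3]{HL}). Spectral shifts do not change $\chi$. Undo the shifts
and take the composition factor of highest weight $\lambda$. This can only
decrease $\chi(V)$. So we may assume that $V=L(M)$, where $M$ involves only that
component. Put $g=\mathcal Z^{\theta^\circ}(M)$. By Proposition \ref{simple}, its
value at $y=1$ is $\chi_q(V)|_{q=\epsilon}$.

\emph{Step 1: a trace formula.} Let $\mathbb T$ be the group of monomials in the
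$\bar Y_k^{\pm1}$ modulo the periodic ones. It is a sum of copies of
$\Z[\rho]/(1+\rho+\dots+\rho^{r-1})$, one for each cycle of length $r$. So
$1-\rho$ is injective on $\mathbb T$. Its image consists of the classes whose
total degree on each such cycle is divisible by $r$.

Let $\operatorname{wt}$ be the ring map $\bar Y_{i,a}\mapsto e^{\omega_i}$,
$y\mapsto y$. Let $B$ be an operator on $\mathcal R$ which commutes with $y$ and
with periodic monomials. Define its matrix, indexed by $\mathbb T$, and its
twisted trace by
$$B_{m',m}=\frac{\operatorname{wt}[B(m)]_{m'}}{\operatorname{wt}(m)},\qquad
\tau(B)=\sum_{m\in\mathbb T}B_{m,\rho(m)}.$$
Composition of operators corresponds to multiplication of matrices.

Let $G$ be multiplication by $g$. For each of $G$, $C$ and $C^{-1}$, the entry
$(m',m)$ vanishes unless $m'/m$ lies in a fixed finite subset of $\mathbb T$. As
$1-\rho$ is injective, all sums below are finite. Since
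$C_{\rho(m'),\rho(m)}=C_{m',m}$,
$$\tau(CGC^{-1})=\sum_{m,m',m''}G_{m',m''}\,
(C^{-1})_{m'',\rho(m)}\,C_{\rho(m),\rho(m')}=\tau(G).$$
Now $\tau(G)$ is the image under $\operatorname{wt}$ of the part of $g$ with
classes in $(1-\rho)\mathbb T$. All its weights lie in $P'$. Hence, at $y=1$,
\begin{equation}\label{trace}
\Pi(\chi(V))\succeq\Pi(\tau(G)),\qquad
\tau(G)=\sum_{m\in\mathbb T}\operatorname{wt}\Bigl(m^{-1}
\bigl[\mathcal Z^{\theta(h_m)}(M)\,\vartheta_{\rho(m)}^{\theta(h_m)}\bigr]_m\Bigr).
\end{equation}
Here $h_m$ is a generic function plus a large multiple of $u(m)$. Every summand
is non-negative by Lemma \ref{pos}(a).

\emph{Step 2: the leading summand.} Since $\lambda\in P'$, the class of $\bar M$
lies in $(1-\rho)\mathbb T$. Choose $m$, involving only cycles of length $r$, such
that $W=\bar M\rho(m)/m$ is periodic. It has weight $\lambda$. Put $h=h_m$. By
Proposition \ref{dual} and Lemma \ref{pos}(b),
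$$m^{-1}\bigl[\mathcal Z^{\theta(h)}(M)\,\vartheta^{\theta(h)}_{\rho(m)}\bigr]_m
\succeq W\,Q\prod_jQ_j^{n_j}.$$
Here $Q$ is an admissible character of highest weight $\kappa_h(\bar M)$,
normalized like the $Q_j$, and the integers $n_j$ are those attached to
$\rho(m)$.

The marked arrows minimize $u(m)$, and $u(\rho(m))$ has the same minimum as $u(m)$
on each cycle. So $\prod_jW_j^{n_j}=\kappa_h(\rho(m)/m)$, and
$$W=\kappa_h(W)=\kappa_h(\bar M)\prod_jW_j^{n_j}.$$
The degree of $Q\prod_j Q_j^{n_j}$ in $y$ is thus bounded in terms of $\lambda$,
and we take $D$ beyond this bound. At $y=1$, the product $WQ\prod_jQ_j^{n_j}$ is
then an admissible character of highest weight $W$. By \eqref{trace},
$\Pi(\chi(V))$ dominates the character of a $U_t({}^L\gh)$-module of highest
weight $\Pi(\lambda)$. Take for $V^L$ its composition factor of that highest
weight.\qed

\subsection{Proof of Theorem \ref{Btype}}

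Let $\g=B_n$, and let $S$ be the spin module. First let $M$ involve one component
of $J$. This component has a single cycle of length $2$, and all $\bar A_k$ are
periodic. Write $\bar M=\bar Y^kW$, where $k\ge0$, $W$ is periodic and $\bar Y$
is one of the two variables of that cycle. Let $h$ mark the other variable.

On this component $\Gamma^c=\Gamma$, and both branches at the central vertex of
$A_{2n-1}$ are chains. So \eqref{triv} gives $\mathcal Z^{\theta(h)}(Y)=\bar Y$.
Also $\mathcal Z^{\theta(h)}(M)=\bar Y^kX$, where $X\succeq0$ involves only
periodic monomials. The automorphisms \eqref{auto} fix $X$. Hence, for every $D$,
$$\mathcal Z^{\theta^\circ}(M)=\mathcal Z^{\theta^\circ}(Y)^kX.$$
It follows that $X$ is a finite sum. Since
$X=\kappa_h(\mathcal Z^{\theta(h)}(M))$, it is admissible at $y=1$ by Proposition
\ref{dual}.

Taking tensor products, every simple module $V$ satisfies
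$\chi(V)=\chi(S)^k\operatorname{wt}(X)$ for some $k\ge0$ and some admissible $X$.
If $k$ is odd, no weight lies in $P'$ and $\Pi(\chi(V))=0$. For even $k$, note
that $\chi_q(L(Y_{n,0})\otimes L(Y_{n,2}))$ lies in $\Y'_q$. By Theorem
\ref{branch}, $\Pi(\chi(S)^2)$ is the character of a $U_t({}^L\gh)$-module.
Therefore so is $\Pi(\chi(V))$. The general case follows by additivity.\qed

\begin{thebibliography}{99}

\bibitem{B} T. Bridgeland, \emph{Scattering diagrams, Hall algebras and
stability conditions}, Algebr. Geom. \textbf{4} (2017).

\bibitem{DM} B. Davison and T. Mandel, \emph{Strong positivity for quantum theta
bases of quantum cluster algebras}, Invent. Math. \textbf{226} (2021).

\bibitem{D} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES
\textbf{44} (1974).

\bibitem{FrR} H. Franzen and M. Reineke, \emph{Semistable Chow--Hall algebras of
quivers and quantized Donaldson--Thomas invariants}, Algebra Number Theory
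\textbf{12} (2018).

\bibitem{FH0} E. Frenkel and D. Hernandez, \emph{Langlands duality for
representations of quantum groups}, Math. Ann. \textbf{349} (2011).

\bibitem{FH} E. Frenkel and D. Hernandez, \emph{Langlands duality for
finite-dimensional representations of quantum affine algebras}, Lett. Math.
Phys. \textbf{96} (2011), 217--261; arXiv:0902.0447.

\bibitem{FM} E. Frenkel and E. Mukhin, \emph{The $q$-characters at roots of
unity}, Adv. Math. \textbf{171} (2002).

\bibitem{FR1} E. Frenkel and N. Reshetikhin, \emph{Deformations of
$\mathcal W$-algebras associated to simple Lie algebras}, Comm. Math. Phys.
\textbf{197} (1998).

\bibitem{FR2} E. Frenkel and N. Reshetikhin, \emph{The $q$-characters of
representations of quantum affine algebras and deformations of
$\mathcal W$-algebras}, Contemp. Math. \textbf{248} (1999).

\bibitem{GMT} D. Galakhov, A. Morozov and N. Tselousov, \emph{Wall-crossing
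effects on quiver BPS algebras}, arXiv:2403.14600.

\bibitem{GTL} S. Gautam and V. Toledano Laredo, \emph{Yangians, quantum loop
algebras, and abelian difference equations}, J. Amer. Math. Soc. \textbf{29}
(2016).

\bibitem{GHKK} M. Gross, P. Hacking, S. Keel and M. Kontsevich, \emph{Canonical
bases for cluster algebras}, J. Amer. Math. Soc. \textbf{31} (2018).

\bibitem{GLW} J. Guo, J.-R. Li and K. Wang, \emph{Langlands branching rule for
type B snake modules}, arXiv:2507.06570.

\bibitem{H} D. Hernandez, \emph{Kirillov--Reshetikhin conjecture: the general
case}, Int. Math. Res. Not. (2010), 149--193.

\bibitem{HL} D. Hernandez and B. Leclerc, \emph{A cluster algebra approach to
$q$-characters of Kirillov--Reshetikhin modules}, J. Eur. Math. Soc.
\textbf{18} (2016).

\bibitem{K} A. King, \emph{Moduli of representations of finite dimensional
algebras}, Quart. J. Math. \textbf{45} (1994).

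\bibitem{KS} M. Kontsevich and Y. Soibelman, \emph{Cohomological Hall algebra,
exponential Hodge structures and motivic Donaldson--Thomas invariants}, Commun.
Number Theory Phys. \textbf{5} (2011).

\bibitem{L} P. Littelmann, \emph{The path model, the quantum Frobenius map and
standard monomial theory}, in: Algebraic groups and their representations,
Kluwer, 1998.

\bibitem{M} K. McGerty, \emph{Langlands duality for representations and quantum
groups at a root of unity}, Comm. Math. Phys. \textbf{296} (2010).

\bibitem{MR} S. Meinhardt and M. Reineke, \emph{Donaldson--Thomas invariants
versus intersection cohomology of quiver moduli}, J. Reine Angew. Math.
\textbf{754} (2019); arXiv:1411.4062.

\bibitem{Na} H. Nakajima, \emph{Quiver varieties and finite dimensional
representations of quantum affine algebras}, J. Amer. Math. Soc. \textbf{14}
(2001).

\bibitem{N1} A. Negu\c{t}, \emph{Category $\mathcal O$ for quantum loop
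algebras}, arXiv:2501.00724.

\bibitem{N2} A. Negu\c{t}, \emph{Quiver moduli and quantum loop algebras},
arXiv:2509.20815.

\bibitem{NW} A. Negu\c{t} and K. Wang, \emph{Folding shuffle algebras and twisted
$q$-characters}, arXiv:2606.02471.

\bibitem{V} M. Varagnolo, \emph{Quiver varieties and Yangians}, Lett. Math. Phys.
\textbf{53} (2000).

\end{thebibliography}
\end{document}
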